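\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\un}{\mathbf 1}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\HCK}{\mathcal H_{\mathrm{CK}}}
\newcommand{\GRK}{G_{\mathrm{RK}}}
\newcommand{\tp}{^{\top}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[Energy conservation and hidden symplecticity]{Energy conservation and hidden symplecticity\\[0.2cm]
{\small a converse to backward error analysis\\ for B-series with finitely many stages}}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Backward error analysis explains why symplectic Runge--Kutta methods nearly conserve the energy of Hamiltonian systems over very long times. We prove the converse. A Runge--Kutta method has this property if and only if it is conjugate to a symplectic Runge--Kutta method, and the conjugating map can be taken to be a Runge--Kutta method too. Every other method shows an energy drift, at a rate proportional to a power of the step size, near a periodic orbit of some polynomial Hamiltonian. The infinitely many conditions on rooted trees which express conjugate symplecticity, or the existence of a modified energy, thus reduce to a finite test on the tableau. The same test decides the existence of a modified energy for general linear methods. We also show that no B-series method which is algebraic on quadratic vector fields can be both energy-preserving and conjugate to a symplectic B-series.
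\end{abstract}

\maketitle

\section{Introduction}
\label{sect:intro}

Butcher \cite{Bu} discovered that the composition of Runge--Kutta methods is governed by a group law on rooted trees. His group is now understood as the group of characters of the Connes--Kreimer Hopf algebra \cite{CK}. Its logarithm is known in numerical analysis as backward error analysis: a method is formally the exact flow of a modified vector field. Murua \cite{Mu} and Chartier, Hairer and Vilmart \cite{CHV} computed this logarithm on trees. Calaque, Ebrahimi-Fard and Manchon \cite{CEM} derived it from the interaction of two Hopf algebras, one for the composition and one for the substitution of B-series. Its best known application concerns Hamiltonian systems. The modified vector field of a symplectic method is Hamiltonian, so the method conserves a modified energy. For analytic Hamiltonians the true energy is then nearly conserved over exponentially long times, as long as the numerical solution stays in a compact set \cite{BG,HL}.

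\smallskip

Symplecticity is not necessary for this. The trapezoidal rule conserves the energy just as well, because it is conjugate to the implicit midpoint rule \cite[VI.8]{HLW}. Which methods conserve the energy over long times has therefore been studied order by order. Faou, Hairer and Pham \cite{FHP} found energy drifts for symmetric Lobatto methods. Chartier, Faou and Murua \cite{CFM} proved that a B-series has a modified energy exactly when it is conjugate to an energy-preserving one. Celledoni, McLachlan, Owren and Quispel \cite{CMOQ} described the relevant spaces of trees, and found many more B-series with a modified energy than conjugate symplectic ones. Hairer and Zbinden \cite{HZ} gave criteria for conjugate symplecticity up to a given order. It is also known that no Runge--Kutta method preserves all polynomial Hamiltonians exactly \cite{C6}. For a given method, however, the existence of a modified energy remained an infinite list of conditions.

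In this paper we determine all Runge--Kutta methods which satisfy these conditions. We show (Theorem \ref{thm:main}) that the following properties of a consistent Runge--Kutta method are equivalent: near conservation of the energy over long times, existence of a modified energy, conjugate symplecticity by an arbitrary formal change of variables, and conjugacy \emph{by a Runge--Kutta method} to a symplectic Runge--Kutta method. The mechanism behind the trapezoidal rule is thus the only one. When these properties fail, there is a polynomial Hamiltonian whose numerical energy changes by a fixed factor in a time of order $h^{-r}$, for some integer $r$, while the numerical solution stays bounded. The properties can be tested on the tableau in finitely many steps. The test extends to general linear methods (Theorem \ref{thm:general}), where it complements the sufficient conditions of \cite{Ha08,DHZ}.

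Methods with a continuum of stages can preserve the energy exactly \cite{QM,Ha10}. Formal B-series which are both energy-preserving and conjugate symplectic exist \cite{CFM}, and it was left open whether an implementable method can have both properties \cite{CMOQ,Ha10,HZ}. We show that this is impossible for every B-series method which reduces to algebraic equations on quadratic vector fields (Theorem \ref{thm:exact}). This includes all continuous-stage methods with a polynomial kernel.

The main tool is a matrix of power series attached to the stages of a method, together with a reduction which identifies stages differing by a shift in time. Transfer functions are familiar from the stability theory of multistep and general linear methods \cite{ESS,Hi}, and our reduction is that of Hundsdorfer and Spijker \cite{HS} with time shifts added. The drift is produced by relative equilibria of adjoint systems. See \cite{DS} for numerical relative equilibria, and \cite{SS} for the link between adjoint systems and symplecticity. The dimension and the degree of the drifting Hamiltonian depend on the method. Partitioned methods and the restriction to separable Hamiltonians are not treated here.

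\smallskip

Section \ref{sect:prelim} fixes the notation for B-series. Transfer matrices, their foldings and the reciprocity condition are introduced in section \ref{sect:transfer}. Section \ref{sect:rot} shows that a failure of reciprocity produces a drift, and section \ref{sect:normal} turns reciprocity into a Runge--Kutta conjugacy. The two halves are put together in section \ref{sect:converse}. Section \ref{sect:exact} deals with exact preservation of the energy. The last section works out some examples.

\section{Preliminaries}
\label{sect:prelim}

\subsection{Characters and B-series}

The ground field is $\R$. Let $T$ be the vector space spanned by the nonempty non-planar rooted trees, and let $\HCK$ be the free commutative algebra on $T$, with unit $\un$. The operator $B_+$ grafts the trees of a forest on a new root, and $\bullet=B_+(\un)$. The coproduct is given by admissible cuts, with the trunk on the right, and satisfies:
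\begin{equation}\label{cocycle}
\Delta B_+(u)=B_+(u)\otimes\un+(\Id\otimes B_+)\Delta(u).
\end{equation}
We write $*$ for the convolution product and $G$ for the group of characters. Characters and infinitesimal characters are determined by their restrictions to $T$, which are arbitrary. An element of $T^*$ is extended by zero to $\un$ and to forests with several components.

For a vector field $f$ and a linear form $\alpha$ on $\HCK$, the associated B-series is
\[
B(\alpha)=\alpha(\un)\,\Id+\sum_{t}h^{|t|}\,\frac{\alpha(t)}{\sigma(t)}\,F_f(t),
\]
where $|t|$ is the number of vertices, $\sigma(t)$ the symmetry factor and $F_f(t)$ the elementary differential of the tree $t$. For $\alpha\in G$ define $K(\alpha)\in T^*$ by $K(\alpha)(B_+u)=\alpha(u)$. Then \cite[III.1]{HLW}:
\[
B(\beta)\circ B(\alpha)=B(\alpha*\beta),\qquad hf\circ B(\alpha)=B\big(K(\alpha)\big).
\]
The trunk of a tree is a tree or is empty. Hence $\alpha\cdot v:=(\alpha*v)|_T$ makes $T^*$ a left module over the convolution algebra, and:
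\begin{equation}\label{module}
(\alpha*\beta)|_T=\alpha\cdot\beta|_T+\beta(\un)\,\alpha|_T .
\end{equation}
By \eqref{cocycle} we also have:
\begin{equation}\label{Kequiv}
K(\alpha*\beta)=\alpha\cdot K(\beta),\qquad \alpha,\beta\in G.
\end{equation}

A character $\psi$ is \emph{consistent} if $\psi(\bullet)=1$. Put $\omega=\log^*\psi$ and $\psi^\tau=\exp^*(\tau\omega)$. The modified vector field of $\psi$ is $h^{-1}B(\omega)$. The operator
\[
D:T^*\to T^*,\qquad Dv=\omega\cdot v,
\]
represents differentiation along $B(\omega)$. It raises the degree, so every power series in $D$ acts on $T^*$, and $\psi^\tau\cdot v=e^{\tau D}v$.

\begin{lem}\label{lem:inj}
If $\omega(\bullet)=1$, then $D$ is injective.
\end{lem}

\begin{proof}
Let $v\ne0$. Among the trees with $v(t)\neq 0$ keep those with the fewest vertices, and among these choose $t$ of maximal height. Let $t^+$ be obtained by grafting a leaf on a highest vertex of $t$. Then $(Dv)(t^+)$ is the sum of the values of $v$ on the trees obtained by removing one leaf from $t^+$. All these trees but $t$ are higher than $t$. Hence $(Dv)(t^+)=v(t)\ne0$.
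\end{proof}

\subsection{Runge--Kutta methods}

A real tableau $(a_{jk},b_k)$ with $s$ stages defines characters $Y_1,\ldots,Y_s$ and $\psi$ by the recursion:
\begin{equation}\label{RK}
Y_j=\sum_k a_{jk}K(Y_k),\qquad \psi=\sum_k b_kK(Y_k)\qquad\text{on }T.
\end{equation}
The abscissae are $c_j=\sum_ka_{jk}$. The characters $\psi$ obtained in this way, consistent or not, form a subgroup $\GRK$ of $G$ \cite{Bu}. This subgroup contains the stages $Y_j$, since a row of the tableau can serve as weights. The tableau is \emph{symplectic} if
\begin{equation}\label{sympl}
b_ja_{jk}+b_ka_{kj}=b_jb_k\qquad\text{for all }j,k .
\end{equation}
In that case the method is symplectic on every Hamiltonian system \cite[VI.4]{HLW}.

\subsection{Conservation of the energy}

Let $\Omega$ be the standard symplectic form on $\R^{2d}$, where $d$ is arbitrary. The vector field $f$ of a Hamiltonian $H$ is given by $dH=\Omega(f,\cdot)$.

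\begin{defn}
Let $\psi\in G$ be consistent.
\begin{enumerate}
\item $\psi$ \emph{has a modified energy} if for every polynomial $H$ there is a formal series $\wt H=H+hH_1+\cdots$ with smooth coefficients such that $\wt H\circ B(\psi)=\wt H$. Equivalently, $\wt H$ is a first integral of $B(\omega)$.
\item $\psi$ is \emph{conjugate symplectic} if for every polynomial $H$ there is a formal map $\Phi=\Id+O(h)$ with smooth coefficients such that $\Phi\circ B(\psi)\circ\Phi^{-1}$ preserves $\Omega$. It is \emph{conjugate symplectic in $G$} if one can take $\Phi=B(\chi)$ for a fixed $\chi\in G$.
\item A Runge--Kutta method \emph{nearly conserves the energy} if the following holds for every polynomial $H$, compact set $\mathcal C$ and integer $r$. The supremum of $|H(y_n)-H(y_0)|$, over all numerical trajectories $y_0,\ldots,y_n$ in $\mathcal C$ with $nh\le h^{-r}$, tends to $0$ with $h$.
\end{enumerate}
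\end{defn}

Nothing is assumed about the way $\wt H$ or $\Phi$ depends on $H$. We will use the classical fact that the modified vector field of a symplectic series $\Id+hf+O(h^2)$ on $\R^{2d}$ is Hamiltonian \cite[IX.3]{HLW}. It shows that a conjugate symplectic character has a modified energy.

\section{Transfer matrices}
\label{sect:transfer}

\subsection{Definition}

\begin{defn}
A \emph{transfer matrix} is an $s\times s$ matrix $\Theta(x)$ of real power series converging near $0$, of the form
\[
\Theta_{jk}(x)=b_k+xL_{jk}(x),\qquad \sum_kb_k=1 .
\]
A \emph{solution} of $\Theta$ is a family $(\omega;Y_1,\ldots,Y_s)$, with $\omega$ an infinitesimal character and $Y_j\in G$, such that:
\begin{equation}\label{stage}
\omega*Y_j=\sum_k\Theta_{jk}(D)K(Y_k)\qquad\text{on }T .
\end{equation}
\end{defn}

Evaluation on $\bullet$ gives $\omega(\bullet)=1$, so $\psi=\exp^*\omega$ is consistent.

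\begin{prop}\label{prop:unique}
Every transfer matrix has solutions. They form a single orbit under the action
\[
(\omega;Y_j)\longmapsto(\chi*\omega*\chi^{-1};\chi*Y_j),\qquad \chi\in G.
\]
One of them satisfies:
\begin{equation}\label{normalized}
Y_j=\sum_kL_{jk}(D)K(Y_k),\qquad \omega=\sum_kb_kK(Y_k)\qquad\text{on }T.
\end{equation}
\end{prop}

\begin{proof}
On a tree $t$, the right-hand sides of \eqref{normalized} involve only the values of $\omega$ and of the $Y_k$ on smaller trees. Hence \eqref{normalized} has a unique solution. It satisfies \eqref{stage}, because $\omega*Y_j=\omega+DY_j$ on $T$. By \eqref{module} and \eqref{Kequiv}, the action of $\chi$ multiplies both sides of \eqref{stage} by $\chi$, so it preserves solutions.

Given any solution, put $Z_j=Y_j-\sum_kL_{jk}(D)K(Y_k)$ on $T$. Then $\omega+DZ_j=\sum_kb_kK(Y_k)$ for every $j$. By Lemma \ref{lem:inj} all the $Z_j$ are equal, and they define a character $Z$. The action of $\chi$ replaces $Z$ by $\chi*Z$. For $\chi=Z^{-1}$ we obtain \eqref{normalized}.
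\end{proof}

\begin{prop}\label{prop:RK}
For a consistent Runge--Kutta method, $(\log^*\psi;Y_1,\ldots,Y_s)$ is a solution of the transfer matrix
\begin{equation}\label{RKtransfer}
\Theta_{jk}(x)=x\,a_{jk}+b_k\,\frac{x}{e^x-1}.
\end{equation}
\end{prop}

\begin{proof}
We have $\psi=\frac{e^D-1}{D}\,\omega$ on $T$. Hence $\omega=\frac{D}{e^D-1}\sum_kb_kK(Y_k)$ by \eqref{RK}, and it remains to add $DY_j=\sum_ka_{jk}DK(Y_k)$.
\end{proof}

\begin{rmk}
For the explicit Euler method $\Theta(x)=x/(e^x-1)$. Equation \eqref{stage} is then the recursion with Bernoulli numbers for the map $\omega$ of \cite{CHV,Mu}, that is, the pre-Lie Magnus expansion discussed in \cite{CEM}.
\end{rmk}

\subsection{Foldings}

The last stage of the trapezoidal rule is the first stage of the next step. The following notion describes all coincidences of this kind.

\begin{defn}
A \emph{folding} of $\Theta$ consists of a surjection $\pi:\{1,\ldots,s\}\to\{1,\ldots,\bar s\}$, real \emph{offsets} $\tau_1,\ldots,\tau_s$, and an $\bar s\times\bar s$ transfer matrix $\bar\Theta$, such that for all $j$ and $\nu$:
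\begin{equation}\label{fold}
\sum_{k:\,\pi(k)=\nu}\Theta_{jk}(x)\,e^{\tau_kx}=e^{\tau_jx}\,\bar\Theta_{\pi(j)\nu}(x).
\end{equation}
The fibres of $\pi$ are called \emph{classes}. The folding is \emph{proper} if $\bar s<s$.
\end{defn}

The weights of $\bar\Theta$ are $\bar b_\nu=\sum_{\pi(k)=\nu}b_k$. Every transfer matrix is a folding of itself, and a folding of a folding is a folding. We may subtract a constant $t_\mu$ from the offsets of each class $\mu$, which multiplies $\bar\Theta_{\mu\nu}$ by $e^{(t_\mu-t_\nu)x}$. We call this a \emph{shift}.

Summing \eqref{fold} over $\nu$ and taking the coefficient of $x$ shows that $\tau_j-\sum_kL_{jk}(0)$ is constant on each class. For a Runge--Kutta method this says that $\tau_j=c_j$ up to a shift. In particular, up to shifts there is at most one folding for each partition of the stages.

\begin{prop}\label{prop:unfold}
Let $\bar\Theta$ be a folding of $\Theta$. For every solution $(\omega;Y_j)$ of $\Theta$ there is a solution $(\omega;\bar Y_\mu)$ of $\bar\Theta$ such that $Y_j=\psi^{\tau_j}*\bar Y_{\pi(j)}$.
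\end{prop}

\begin{proof}
Start from a solution of $\bar\Theta$ and define $Y_j$ by this formula. On $T$ we have $\omega*Y_j=e^{\tau_jD}(\omega*\bar Y_{\pi(j)})$ and $K(Y_k)=e^{\tau_kD}K(\bar Y_{\pi(k)})$. So \eqref{stage} follows from \eqref{fold}. The construction commutes with the action of $G$, hence it yields every solution of $\Theta$ by Proposition \ref{prop:unique}.
\end{proof}

\subsection{Reciprocity}

\begin{defn}
A transfer matrix is \emph{reciprocal} if
\begin{equation}\label{recip}
b_j\,\Theta_{jk}(x)=b_k\,\Theta_{kj}(-x)\qquad\text{for all }j,k.
\end{equation}
A folding is called reciprocal if $\bar\Theta$ is.
\end{defn}

Shifts preserve reciprocity. For the matrix \eqref{RKtransfer}, condition \eqref{recip} is equivalent to \eqref{sympl}, because:
\begin{equation}\label{bern}
\frac1{e^x-1}+\frac1{e^{-x}-1}=-1 .
\end{equation}

\begin{prop}\label{prop:energy}
If $\Theta$ has a reciprocal folding and $(\omega;Y_j)$ is a solution of $\Theta$, then $\exp^*\omega$ has a modified energy.
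\end{prop}

\begin{proof}
By Proposition \ref{prop:unfold} we may assume that $\Theta$ itself is reciprocal. Put $y_j=B(Y_j)$ and $f_j=f\circ y_j$, and write $D$ also for differentiation along $B(\omega)$. By \eqref{stage} we have $Dy_j=h\sum_k\Theta_{jk}(D)f_k$. Let $D_1$ and $D_2$ act on the first and second argument of $\Omega$. By antisymmetry:
\begin{align*}
D\sum_jb_jH(y_j)&=h\sum_{j,k}b_j\,\Omega\big(f_j,\Theta_{jk}(D)f_k\big)\\
&=\frac h2\sum_{j,k}\big(b_j\Theta_{jk}(D_2)-b_k\Theta_{kj}(D_1)\big)\,\Omega(f_j,f_k).
\end{align*}
By \eqref{recip}, $b_j\Theta_{jk}(x_2)-b_k\Theta_{kj}(x_1)=(x_1+x_2)\,m_{jk}(x_1,x_2)$ for some power series $m_{jk}$. Since $D_1+D_2=D$, the series
\[
\wt H=\sum_jb_jH(y_j)-\frac h2\sum_{j,k}m_{jk}(D_1,D_2)\,\Omega(f_j,f_k)=H+O(h)
\]
satisfies $D\wt H=0$.
\end{proof}

\section{Rotating solutions}
\label{sect:rot}

\subsection{Test systems}

Let $E=\C^n$, seen as a real Euclidean space, with coordinates $w_1,\ldots,w_n$. We write $z=w_1$. Let $N=\mathrm{diag}(im_1,\ldots,im_n)$, where the \emph{weights} $m_l$ are positive integers and $m_1=1$. Then $N$ is invertible and $N\tp=-N$. A vector field $X$ on $E$ is \emph{equivariant} if it commutes with the rotations $e^{tN}$. It then satisfies:
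\begin{equation}\label{equiv}
X'(q)Nq=NX(q).
\end{equation}
We denote by $I$ the invariant real polynomial map whose components are $|z|^2$ and the real and imaginary parts of $w_l\bar z^{\,m_l}$, $l\geq2$. On the set $\{z\neq0\}$, the fibres of $I$ are the orbits of the rotations, and the kernel of $dI(q)$ is $\R Nq$.

\begin{defn}
A \emph{test system} is an equivariant real polynomial vector field $X$ on such a space, with a point $q_0$ and a real number $\rho_0\ne0$, such that $z(q_0)>0$, $X(q_0)=\rho_0Nq_0$, and $0$ is an algebraically simple eigenvalue of $X'(q_0)-\rho_0N$.
\end{defn}

An example is $X(z)=iz+z(1-|z|^2)$ on $\C$, with $q_0=\rho_0=1$. By \eqref{equiv} the kernel of $X'(q_0)-\rho_0N$ is spanned by $Nq_0$. Let $p_0$ span the kernel of the transpose. Simplicity of the eigenvalue gives $\langle p_0,X(q_0)\rangle\ne0$.

To a test system we attach the polynomial Hamiltonian on $E\times E$, and its vector field:
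\[
H(q,p)=\langle p,X(q)\rangle,\qquad f(q,p)=\big(X(q),\,-X'(q)\tp p\big).
\]
The point $(q_0,p_0)$ lies on a periodic orbit of $f$ with nonzero energy. For real $\rho$ and $\kappa$ put $\Lambda(q,p)=(\rho Nq,(\kappa+\rho N)p)$. Then $f$ commutes with $e^{t\Lambda}$, and:
\begin{equation}\label{Hscale}
H\circ e^{t\Lambda}=e^{t\kappa}H .
\end{equation}

A \emph{rotating solution} of a transfer matrix $\Theta$ consists of real analytic germs $\rho(h)$, $\kappa(h)$ and $y_j(h)=(Q_j,P_j)$, with values $\rho_0$, $0$ and $(q_0,p_0)$ at $h=0$, such that:
\begin{equation}\label{rot}
\Lambda y_j=\sum_k\Theta_{jk}(h\Lambda)\,f(y_k).
\end{equation}
We call $\kappa$ its \emph{drift exponent}. The first component of \eqref{rot} reads:
\begin{equation}\label{rotQ}
\rho NQ_j=\sum_k\Theta_{jk}(h\rho N)\,X(Q_k).
\end{equation}
Let $\mathbf S(\kappa)$ be the operator on $E^s$ with blocks $(\kappa+\rho N)^{-1}\Theta_{jk}\big(h(\kappa+\rho N)\big)$, and let $\mathbf X$ be block diagonal with blocks $X'(Q_j)$. The second component of \eqref{rot} reads:
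\begin{equation}\label{rotP}
\mathbf M(\kappa)P=0,\qquad \mathbf M(\kappa):=\Id+\mathbf S(\kappa)\mathbf X\tp .
\end{equation}

\begin{lem}\label{lem:IFT}
Every test system has a rotating solution. The solution $(\rho,Q)$ of \eqref{rotQ} is locally unique under the condition $\mathrm{Im}\,z(Q_1)=0$, and $\kappa$ is the only root of $\det\mathbf M$ near $0$. This root is simple.

If $\xi$ is a small element of a finite-dimensional space of equivariant polynomial fields, then $X+\xi$ is again a test system, and $\rho$, $Q$, $\kappa$ are jointly analytic in $(h,\xi)$.
\end{lem}

\begin{proof}
The linearization of \eqref{rotQ} at $h=0$ is
\[
\rho_0N\,\delta Q_j+\delta\rho\,Nq_0=X'(q_0)\sum_kb_k\,\delta Q_k .
\]
It forces all the $\delta Q_j$ to be equal to one vector $\delta Q$, with $(X'(q_0)-\rho_0N)\delta Q=\delta\rho\,Nq_0$. Since the eigenvalue $0$ is simple, $\delta\rho=0$ and $\delta Q\in\R Nq_0$. The condition on $z(Q_1)$ then gives $\delta Q=0$. So the implicit function theorem applies, with parameters $(h,\xi)$. At $h=0$ it gives a point and a frequency which make $X+\xi$ a test system.

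The matrix $\Theta(0)$ has rank one and trace one. Hence at $h=0$:
\[
\det\mathbf M(\kappa)=\frac{\det\big(\kappa+(X'(q_0)-\rho_0N)\tp\big)}{\det(\kappa+\rho_0N)} .
\]
This has a simple root at $\kappa=0$, which continues analytically. At this root the kernel of $\mathbf M$ is a line depending analytically on the parameters. For $h=0$ it is spanned by $(p_0,\ldots,p_0)$.
\end{proof}

\subsection{Separation of the stages}

We need a way to enlarge test systems. Fix $s$, and let $m\ge1$. For each monomial $g$ of degree less than $s$ in the components of $I$, adjoin a coordinate $w_g$ of weight $m$, with the equation:
\[
\dot w_g=z^m\,g\big(I(q)\big).
\]
The result is a test system, because $X'(q_0)-\rho_0N$ becomes block triangular with the invertible new block $-im\rho_0$. We call it the \emph{extension of weight $m$}. By uniqueness, $\rho$ and the old coordinates of the $Q_j$ are unchanged. Polynomial interpolation gives the following property.
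\begin{itemize}
\item[$(\ast)$] If at most $s$ points $q$ with $z(q)\ne0$ lie on distinct orbits, the corresponding vectors $\big(z(q)^mg(I(q))\big)_g$ are linearly independent over $\C$.
\end{itemize}

\begin{lem}\label{lem:sep}
If $\Theta$ has no proper folding, there is a test system for which $Q_1,\ldots,Q_s$ lie on distinct orbits for all small $h\ne0$.
\end{lem}

\begin{proof}
For a given test system, put $j$ and $k$ in the same class if $I(Q_j)=I(Q_k)$ identically in $h$. By analyticity, different classes give different orbits for all small $h\neq0$. Choose a test system with the largest possible number of classes. Let $j_\mu$ be a representative of the class $\mu$, and let $\pi(j)$ be the class of $j$.

For $\mu=\pi(j)$, the quotient $z(Q_j)/z(Q_{j_\mu})$ is analytic, has modulus one and equals $1$ at $h=0$. Hence there is a real analytic germ $\tau_j(h)$ such that:
\begin{equation}\label{phase}
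Q_j=e^{\tau_j(h)\,h\rho N}Q_{j_\mu}.
\end{equation}
Pass to the extension of weight $m$. Its classes refine the old ones, so they are the same by maximality. The angle in \eqref{phase} is determined by the coordinate $z$, so \eqref{phase} also holds for the new coordinates.

Put $x=imh\rho(h)$. By \eqref{rotQ} and \eqref{phase} the new coordinates satisfy:
\[
im\rho\;w_g(Q_j)=\sum_\nu\Big(\sum_{\pi(k)=\nu}\Theta_{jk}(x)e^{\tau_k(h)x}\Big)\,z(Q_{j_\nu})^m\,g\big(I(Q_{j_\nu})\big).
\]
We compare this for $j$ and $j_\mu$, using $w_g(Q_j)=e^{\tau_j(h)x}w_g(Q_{j_\mu})$ and $(\ast)$. It follows that for each $\nu$ the convergent series
\[
\Psi(h,x)=\sum_{\pi(k)=\nu}\Big(\Theta_{jk}(x)-e^{\tau_j(h)x}\,\Theta_{j_\mu k}(x)\Big)e^{\tau_k(h)x}
\]
vanishes on the curve $x=imh\rho(h)$. This holds for every $m\ge1$. If $\Psi$ were nonzero, its lowest homogeneous component would vanish on infinitely many lines, which is impossible. So $\Psi=0$.

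The identity $\Psi(0,x)=0$ is \eqref{fold}, with offsets $\tau_j(0)$ and with $\bar\Theta_{\mu\nu}(x)=\sum_{\pi(k)=\nu}\Theta_{j_\mu k}(x)e^{\tau_k(0)x}$. This folding is not proper, so all classes are singletons.
\end{proof}

\subsection{The drift exponent}

\begin{thm}\label{thm:drift}
If $\Theta$ has no reciprocal folding, then some test system has a rotating solution of $\Theta$ whose drift exponent is not identically zero.
\end{thm}

\begin{proof}
If $(\bar y_\mu)$ is a rotating solution of a folding $\bar\Theta$, then by \eqref{fold} the points $y_j=e^{\tau_jh\Lambda}\bar y_{\pi(j)}$ form a rotating solution of $\Theta$ with the same $\Lambda$. Passing to a folding of minimal size, we may therefore assume that $\Theta$ has no proper folding. We suppose that $\kappa\equiv0$ for every test system, and we prove that $\Theta$ is reciprocal.

Take the test system of Lemma \ref{lem:sep}, and extend it with weight $1$ and then with weight $2$. From now on $X$ and $I$ refer to this larger system. Let $\mathcal E$ be the finite-dimensional space spanned by the equivariant fields
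\[
g\big(I(q)\big)\,\big(\zeta_1z^{m_1},\ldots,\zeta_nz^{m_n}\big),\qquad \zeta\in\C^n,
\]
where $g$ is a real polynomial of degree less than $2s$. By our assumption and Lemma \ref{lem:IFT}, the drift exponent of $X+\xi$ vanishes for all $(h,\xi)$ in a neighbourhood of $(0,0)$ in $\R\times\mathcal E$.

\smallskip

\emph{First variation.} Fix a small $h\ne0$, and write $\mathbf S$ and $\mathbf M$ for the values at $\kappa=0$. Let $W$ span the kernel of $\mathbf M\tp$, and put $\ell=\mathbf S\tp W$. Then $W=-\mathbf X\ell$, so that:
\begin{equation}\label{ell}
\ell=-\mathbf S\tp\mathbf X\,\ell,\qquad \ell\neq0 .
\end{equation}
Suppose that $\xi\in\mathcal E$ vanishes at all the $Q_k$. Then $(\rho,Q)$ is also the solution of \eqref{rotQ} for $X+\varepsilon\xi$ when $\varepsilon$ is small. Hence the corresponding matrix $\mathbf M$ is singular for all small $\varepsilon$. At $\varepsilon=0$ its adjugate is a nonzero multiple of $PW\tp$. Differentiating the determinant gives:
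\begin{equation}\label{firstvar}
\sum_k\big\langle \xi'(Q_k)\,\ell_k,\;P_k\big\rangle=0 .
\end{equation}

Fix $j$, write $I_k=I(Q_k)$, and let $\eta$ be any linear form. We take
\[
g(I)=\eta(I-I_j)\prod_{k\ne j}\frac{|I-I_k|^2}{|I_j-I_k|^2},
\]
and we choose $\zeta$ so that $(\zeta_lz^{m_l})_l$ equals $P_j$ at the point $Q_j$. The resulting field $\xi$ vanishes at every $Q_k$, and its derivative vanishes at $Q_k$ for $k\ne j$. So \eqref{firstvar} becomes $|P_j|^2\,\eta\big(dI(Q_j)\ell_j\big)=0$. Now $P_j$ is close to $p_0\ne0$, and $\eta$ is arbitrary. Therefore:
\[
\ell_j=\lambda_j\,NQ_j\qquad\text{for some }\lambda=\lambda(h)\in\R^s\setminus\{0\}.
\]

\smallskip

\emph{Reciprocity.} The block $(j,k)$ of $\mathbf S\tp$ is $-(\rho N)^{-1}\Theta_{kj}(-h\rho N)$. Hence \eqref{ell} and \eqref{equiv} give
\[
\lambda_j\,\rho NQ_j=\sum_k\lambda_k\,\Theta_{kj}(-h\rho N)\,X(Q_k).
\]
Comparing with \eqref{rotQ}, we obtain:
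\[
\sum_k\big(\lambda_j\Theta_{jk}(h\rho N)-\lambda_k\Theta_{kj}(-h\rho N)\big)X(Q_k)=0 .
\]
We read this in the coordinates added by the two extensions. By $(\ast)$:
\begin{equation}\label{lambda}
\lambda_j\Theta_{jk}(x)=\lambda_k\Theta_{kj}(-x)\qquad\text{for }x=ih\rho(h)\text{ and for }x=2ih\rho(h).
\end{equation}

Choose $j$ with $b_j\ne0$. Then $r_k(x)=\Theta_{jk}(x)/\Theta_{kj}(-x)$ is holomorphic near $0$, and $\lambda_k=\lambda_jr_k(x)$ at both values of $x$. In particular $\lambda_j\ne0$. As $h$ varies we get $r_k(x)=r_k(2x)$ identically, so $r_k$ is the constant $b_k/b_j$. Thus $\lambda(h)$ is a nonzero multiple of $b$. Now \eqref{lambda} gives \eqref{recip} for all pairs of indices and all small imaginary $x$, hence identically.
\end{proof}

\section{From reciprocity to a Runge--Kutta conjugacy}
\label{sect:normal}

A reciprocal folding is in general not of the form \eqref{RKtransfer}, since its stages may depend on stages of several other steps. We show that they can be regrouped into the steps of a symplectic method.

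\begin{prop}\label{prop:normal}
Let $\psi$ be a consistent Runge--Kutta method with $s$ stages whose transfer matrix has a reciprocal folding. Then $\psi=\chi*\varphi*\chi^{-1}$, where $\chi\in\GRK$ and $\varphi$ is given by a symplectic tableau with at most $s$ stages.
\end{prop}

\begin{proof}
\emph{The lattice of offsets.} We expand $1/(e^x-1)=\sum_{n\ge1}e^{-nx}$ for $x>0$. By \eqref{RKtransfer} and \eqref{fold}, $\bar\Theta_{\mu\nu}(x)/x=\sum_t\gamma_{\mu\nu}(t)e^{tx}$, where for any $j$ in the class $\mu$:
\begin{equation}\label{kernel}
\gamma_{\mu\nu}(t)=\sum_{\substack{\pi(k)=\nu\\ \tau_k=\tau_j+t}}a_{jk}\;+\sum_{\substack{\pi(k)=\nu,\ n\geq1\\ \tau_k-n=\tau_j+t}}b_k .
\end{equation}
Such an expansion is unique, so the right-hand side does not depend on the choice of $j$.

Let $\beta_\nu(u)$ be the sum of the $b_k$ with $\pi(k)=\nu$ and $\tau_k\equiv u$ modulo $1$. For very negative $t$ we have $\gamma_{\mu\nu}(t)=\beta_\nu(\tau_j+t)$. Hence every $\beta_\nu$ is invariant under the group $\Gamma\subset\R$ generated by $1$ and by the differences of offsets within a class. Some $\beta_\nu$ is nonzero, and its support is finite modulo $1$. Therefore $\Gamma=\frac1m\Z$ for some integer $m\ge1$.

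After a shift all offsets lie in $\Gamma$. Then $\beta_\nu$ is constant on $\Gamma$, with value $\beta_\nu=\bar b_\nu/m$. Consequently $\bar\Theta_{\mu\nu}(x)/x$ differs from $\beta_\nu/(e^{x/m}-1)$ by a finite sum of exponentials. Using \eqref{bern}, reciprocity becomes:
\begin{equation}\label{tournament}
\beta_\mu\gamma_{\mu\nu}(t)+\beta_\nu\gamma_{\nu\mu}(-t)=\beta_\mu\beta_\nu\qquad\text{for all }t\in\Gamma .
\end{equation}
Call the class $\mu$ \emph{active} if $\beta_\mu\neq0$. By \eqref{tournament}, $\bar\Theta_{\mu\nu}=0$ when $\mu$ is active and $\nu$ is not.

\smallskip

\emph{Ordering the stages.} A \emph{point} is a pair $(\mu,t)$ with $\mu$ active and $t\in\Gamma$. We say that $(\mu,t)$ \emph{depends on} $(\nu,t')$ if $\gamma_{\mu\nu}(t'-t)\ne0$. We write $v'\preceq v$ if there is a chain of dependences, possibly empty, from $v$ to $v'$. This preorder is invariant under translations in $t$. It is total by \eqref{tournament}.

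We say that the point $(\pi(j),\tau_j+n)$ \emph{occurs at step} $n\in\Z$. Every point occurs at some step, because $\beta_\mu$ does not vanish on $\Gamma$. By \eqref{kernel}, a point occurring at step $n$ depends only on points occurring at steps $\le n$. Hence:
\begin{equation}\label{causal}
(\nu,t')\preceq(\mu,t)\quad\Longrightarrow\quad t'\le t+\max_j\tau_j-\min_j\tau_j .
\end{equation}

It follows that $v\prec v+\frac1m$ strictly for every point $v$. Indeed, otherwise $v+\frac nm\preceq v$ for all $n\geq 0$, contradicting \eqref{causal}. Fix a point $v_0$. By \eqref{causal} and totality, $(\mu,t)\prec v_0$ for very negative $t$, and $v_0\prec(\mu,t)$ for large $t$. So for each active class there is a unique $t_\mu\in\Gamma$ with
\[
v_0\preceq(\mu,t_\mu)\prec v_0+\tfrac1m .
\]
After another shift we may assume that all $t_\mu$ are zero. Then $(\mu,0)\prec(\nu,t)$ for all $t>0$, so $\gamma_{\mu\nu}(t)=0$ for $t>0$. By \eqref{tournament}, $\gamma_{\mu\nu}(t)=\beta_\nu$ for $t<0$. Thus, for active $\mu$ and $\nu$:
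\begin{equation}\label{activeblock}
\bar\Theta_{\mu\nu}(x)=x\,\gamma_{\mu\nu}(0)+\beta_\nu\,\frac{x}{e^{x/m}-1}.
\end{equation}

\smallskip

\emph{The conjugacy.} By \eqref{tournament} at $t=0$, the tableau $(\gamma_{\mu\nu}(0),\beta_\nu)$ indexed by the active classes is symplectic. Let $\varphi_0$ be its character, let $Y^0_\mu$ be its stages, and put $\varphi=\varphi_0^{\,m}$. The tableau of this composition is symplectic. It has at most $s$ stages, since every active class has at least $m$ elements.

The computation of Proposition \ref{prop:RK} shows that $(\log^*\varphi;Y^0_\mu)$ is a solution of the transfer matrix \eqref{activeblock}. On the other hand, Proposition \ref{prop:unfold} gives a solution $(\log^*\psi;\bar Y_\mu)$ of $\bar\Theta$ with $Y_j=\psi^{\tau_j}*\bar Y_{\pi(j)}$. Its active part is also a solution of \eqref{activeblock}. By Proposition \ref{prop:unique} there is $\chi\in G$ with
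\[
\psi=\chi*\varphi*\chi^{-1},\qquad \bar Y_\mu=\chi*Y^0_\mu .
\]
For $j$ in an active class we obtain $Y_j=\chi*\varphi_0^{\,m\tau_j}*Y^0_{\pi(j)}$. Here $m\tau_j$ is an integer, and $Y_j$, $\varphi_0$, $Y^0_{\pi(j)}$ belong to the group $\GRK$. Hence $\chi\in\GRK$.
\end{proof}

\section{The converse of backward error analysis}
\label{sect:converse}

\subsection{Runge--Kutta methods}

\begin{thm}\label{thm:main}
For a consistent Runge--Kutta method $\psi$ with $s$ stages, the following are equivalent.
\begin{enumerate}
\item $\psi=\chi*\varphi*\chi^{-1}$, where $\chi$ is a Runge--Kutta method and $\varphi$ is given by a symplectic tableau with at most $s$ stages.
\item $\psi$ is conjugate symplectic.
\item $\psi$ has a modified energy.
\item $\psi$ nearly conserves the energy.
\item The matrix \eqref{RKtransfer} has a reciprocal folding.
\end{enumerate}
If these properties fail, there are a polynomial Hamiltonian $H$, an integer $r\ge1$, a constant $c\ne0$ and initial values $y_0(h)$ such that, for all small $h>0$:
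\begin{equation}\label{driftlaw}
H(y_n)=e^{nh\kappa(h)}H(y_0),\qquad \kappa(h)=c\,h^r+O(h^{r+1}).
\end{equation}
Here $y_0(h)$ converges to a point of a periodic orbit with nonzero energy, and $y_n$ stays in a fixed compact set as long as $nh|\kappa|\le1$.
\end{thm}

\begin{proof}
The implication $(1)\Rightarrow(2)$ is clear, and $(2)\Rightarrow(3)$ was recalled in section \ref{sect:prelim}. Assume $(3)$, and truncate $\wt H$ after the term $h^{r+1}$. On a compact set this truncation changes by $O(h^{r+2})$ per step, hence by $O(h)$ in $h^{-r-1}$ steps. This gives $(4)$. Proposition \ref{prop:normal} is the implication $(5)\Rightarrow(1)$.

Suppose now that $(5)$ fails, and take the rotating solution given by Theorem \ref{thm:drift}. To distinguish its stages from the numerical trajectory we denote them by $y^{(j)}$. Put
\[
y_0=h\,(e^{h\Lambda}-\Id)^{-1}\sum_kb_kf(y^{(k)}).
\]
Since $\Lambda$ is invertible, $y_0$ is analytic in $h$, with value $(q_0,p_0)$ at $h=0$. By \eqref{rot} and \eqref{RKtransfer}:
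\[
y^{(j)}=y_0+h\sum_ka_{jk}f(y^{(k)}),\qquad y_0+h\sum_kb_kf(y^{(k)})=e^{h\Lambda}y_0 .
\]
So the $y^{(j)}$ are the stages of the first step. As $f$ commutes with $e^{t\Lambda}$, the numerical solution is $y_n=e^{nh\Lambda}y_0$. Now \eqref{Hscale} gives \eqref{driftlaw}. While $nh|\kappa|\le1$ the solution stays bounded, and at the end of this time the energy has been multiplied by a factor close to $e^{\pm1}$. Hence $(4)$ fails.
\end{proof}

Condition $(5)$ is a finite test. For each partition of the stages one takes $\tau_j=c_j$ and checks \eqref{fold} and \eqref{recip}. After multiplication by $(e^x-1)/x$ these are identities between finite sums of exponentials. In many cases no folding is possible at all. Recall that the \emph{stability function} $R$ is the rational function by which the method acts on a linear equation.

\begin{cor}\label{cor:simple}
Suppose that $R$ is not a proper power of a rational function. Then, in any reciprocal folding, the abscissae within a class differ by integers. If moreover no two abscissae differ by an integer, the method nearly conserves the energy if and only if its tableau is symplectic.
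\end{cor}

\begin{proof}
In the proof of Proposition \ref{prop:normal}, $R$ is the $m$-th power of the stability function of $\varphi_0$. So $m=1$, and the differences $c_j-c_k=\tau_j-\tau_k$ within a class lie in $\Gamma=\Z$. If all classes are singletons, reciprocity is \eqref{sympl}.
\end{proof}

\subsection{General linear methods}

The criterion does not depend on the special form \eqref{RKtransfer}.

\begin{thm}\label{thm:general}
Let $(\omega;Y_j)$ be a solution of a transfer matrix $\Theta$. Then $\exp^*\omega$ has a modified energy if and only if $\Theta$ has a reciprocal folding.
\end{thm}

\begin{proof}
One direction is Proposition \ref{prop:energy}. Suppose that $\Theta$ has no reciprocal folding. Having a modified energy is invariant under conjugation in $G$, so we may assume \eqref{normalized}.

Take the rotating solution of Theorem \ref{thm:drift}, and put $y=\Lambda^{-1}\sum_kb_kf(y_k)$. By \eqref{rot}, the curves $y(t)=e^{t\Lambda}y$ and $y_j(t)=e^{t\Lambda}y_j$ satisfy:
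\[
\dot y(t)=\sum_kb_kf\big(y_k(t)\big),\qquad y_j(t)=y(t)+h\sum_kL_{jk}(h\partial_t)f\big(y_k(t)\big).
\]
In power series of $h$ with coefficients smooth in $t$, these equations determine their solution recursively from $y(0)$. By \eqref{normalized} they are also satisfied by the formal trajectory of $h^{-1}B(\omega)$ starting at $y(0)$, together with its images under the $B(Y_j)$. So $y(t)$ is this trajectory, and a modified energy $\wt H$ would be constant along it.

Write $y(0)=(q,p)$. At the time $t=2\pi/\rho(h)$ we have $y(t)=(q,e^{2\pi\kappa/\rho}p)$. Since $H$ is linear in $p$:
\[
\wt H\big(y(t)\big)-\wt H\big(y(0)\big)=\frac{2\pi\kappa}{\rho}\big(H(q_0,p_0)+O(h)\big)\neq0 .
\]
This is a contradiction.
\end{proof}

Consider a general linear method, with stage vector $\mathbf y$:
\[
\mathbf y=h\mathsf Af(\mathbf y)+\mathsf U\,y^{[n]},\qquad y^{[n+1]}=h\mathsf Bf(\mathbf y)+\mathsf V\,y^{[n]} .
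\]
We assume that $1$ is an algebraically simple eigenvalue of $\mathsf V$, with right and left eigenvectors $u$ and $v$ such that $v\tp u=1$. We also assume the usual consistency conditions: all entries of $\mathsf Uu$ equal $1$, and the entries of $b\tp=v\tp\mathsf B$ add up to $1$. Then $x(e^x-\mathsf V)^{-1}\mathsf B=ub\tp+x\mathsf C(x)$ with $\mathsf C$ holomorphic near $0$, and
\begin{equation}\label{GLM}
\Theta(x)=x\mathsf A+x\,\mathsf U(e^x-\mathsf V)^{-1}\mathsf B
\end{equation}
is a transfer matrix, with $L=\mathsf A+\mathsf U\mathsf C$.

Let $(\omega;Y_j)$ be its solution \eqref{normalized}, let $\psi=\exp^*\omega$, and let $\mathbf K$ be the column of the $K(Y_j)$. We have the identity $ub\tp(e^x-1)/x+(e^x-\mathsf V)\mathsf C(x)=\mathsf B$. It shows that one step of the method carries the starting vector $y^{[0]}=u\,\Id+B(\mathsf C(D)\mathbf K)$ to $y^{[0]}\circ B(\psi)$, with stages $B(Y_j)$. Thus $\psi$ is an underlying one-step method in the sense of \cite[XV.8]{HLW}.

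\begin{cor}\label{cor:GLM}
The underlying one-step method $\psi$ has a modified energy if and only if the matrix \eqref{GLM} has a reciprocal folding. If it has none, then for some polynomial Hamiltonian the general linear method has exact solutions whose stage energies follow the law \eqref{driftlaw}.
\end{cor}

\begin{proof}
The first assertion is Theorem \ref{thm:general}. For the second, let $\mathbf y$ be the column of the stages of the rotating solution of Theorem \ref{thm:drift}. Start from $y^{[0]}=h(e^{h\Lambda}-\mathsf V)^{-1}\mathsf Bf(\mathbf y)$, where $e^{h\Lambda}$ acts on each component. By \eqref{rot} the stages of step $n$ are $e^{nh\Lambda}\mathbf y$, and \eqref{Hscale} applies.
\end{proof}

With one stage, reciprocity says that $\Theta$ is even. For an irreducible linear multistep method this is the symmetry of the method, in agreement with \cite{Ha08}. As always with underlying one-step methods, a modified energy gives no control of parasitic solutions.

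\section{Exact preservation of the energy}
\label{sect:exact}

We call $\psi\in G$ \emph{algebraic} if, for every vector field of degree at most two and every initial point, the components of $B(\psi)$ are algebraic power series in $h$. This holds whenever a step is obtained from finitely many polynomial equations with an invertible Jacobian at $h=0$. Examples are Runge--Kutta, multiderivative and Rosenbrock methods. So are continuous-stage methods with a polynomial kernel, because on polynomial vector fields their integrals can be replaced by exact quadratures. Integrators which use the exponential of the Jacobian are not algebraic.

\begin{thm}\label{thm:exact}
No consistent algebraic $\psi\in G$ is conjugate symplectic in $G$ and preserves every cubic Hamiltonian exactly.
\end{thm}

\begin{proof}
Consider the Hamiltonians
\[
H=\sum_{j=1}^3x_ju_jv_j+u_1u_2u_3,\qquad \dot u_j=x_ju_j,\qquad \dot v_j=-x_jv_j-u_ku_l,
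\]
where $\{j,k,l\}=\{1,2,3\}$. By induction on trees, a character $\alpha$ acts by
\[
u_j\mapsto R_\alpha(hx_j)u_j,\qquad v_j\mapsto R_\alpha(-hx_j)v_j+hC^\alpha_j(hx_1,hx_2,hx_3)\,u_ku_l ,
\]
where $R_\alpha$ and $C^\alpha_j$ are power series with $R_\alpha(0)=1$ and $C_j^\alpha(0)=-\alpha(\bullet)$. By homogeneity we may put $h=1$ and treat the $x_j$ as formal variables. With $U=u_1u_2u_3$ and $J_j=u_jv_j$ we get:
\[
J_j\circ B(\alpha)=S_\alpha(x_j)J_j+\gamma^\alpha_j\,U,\qquad U\circ B(\alpha)=\Pi_\alpha U .
\]
Here $S_\alpha(x)=R_\alpha(x)R_\alpha(-x)$, $\gamma_j^\alpha=R_\alpha(x_j)C^\alpha_j$ and $\Pi_\alpha=R_\alpha(x_1)R_\alpha(x_2)R_\alpha(x_3)$.

Suppose that $B(\chi)\circ B(\psi)=B(\varphi)\circ B(\chi)$ with $\varphi$ symplectic. Then $R_\psi=R_\varphi$, and we write $R$ and $\Pi$ for the common series. Preservation of $\sum_jdu_j\wedge dv_j$ by $\varphi$ gives $R(x)R(-x)=1$ and $\gamma_1^\varphi=\gamma_2^\varphi=\gamma_3^\varphi=:\gamma^\varphi$. We compose $J_j$ with both sides of the conjugacy relation and compare the coefficients of $U$. This gives:
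\begin{equation}\label{conjcubic}
S_\chi(x_j)\,\gamma_j^\psi\equiv\gamma^\varphi\,\Pi_\chi\pmod{\Pi-1},\qquad j=1,2,3 .
\end{equation}
The right-hand side is an invertible series, since $\gamma^\varphi(0)=-1$.

Preservation of $H=\sum_jx_jJ_j+U$ by $\psi$ means that $\sum_jx_j\gamma^\psi_j+\Pi-1=0$. Together with \eqref{conjcubic} this yields:
\[
\sum_j\frac{x_j}{S_\chi(x_j)}\equiv0\pmod{\Pi-1}.
\]
Use the coordinate $\theta=\log R(x)=x+O(x^2)$, and write $x/S_\chi(x)=g(\theta)$. The last relation says that $g(\theta_1)+g(\theta_2)+g(-\theta_1-\theta_2)=0$. Hence $g$ is linear, and $g(\theta)=\theta$ by its leading term. So $S_\chi(x)\log R(x)=x$.

Finally $\Pi=1$ at the point $(x,0,-x)$. There \eqref{conjcubic} gives $S_\chi(x)\gamma^\psi_1=\gamma^\psi_2$, and therefore:
\begin{equation}\label{logR}
\log R(x)=x\,\frac{\gamma_1^\psi(x,0,-x)}{\gamma_2^\psi(x,0,-x)} .
\end{equation}
If $\psi$ is algebraic, then $R$ and the right-hand side of \eqref{logR} are algebraic series in $x$. To see this, apply the definition with $(x_1,x_2,x_3)=(1,0,-1)$ at the point $u=(1,1,1)$, $v=0$. So $R$ and $\log R$ would both be meromorphic on some compact Riemann surface. But $dR/R$ has a nonzero residue at a zero of the nonconstant function $R$, whereas the differential of a meromorphic function has no residues.
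\end{proof}

In particular, the finiteness of the number of stages is essential in Theorem \ref{thm:main}. An energy-preserving continuous-stage method with a polynomial kernel has the modified energy $H$ itself, but it is never conjugate symplectic in $G$.

\section{Some computations}
\label{sect:comp}

\subsection{Lobatto methods}

For the trapezoidal rule we put both stages in one class, with offsets $0$ and $1$. Then
\[
\bar\Theta(x)=\frac x2\,\frac{e^x+1}{e^x-1},
\]
which is even. It is the transfer matrix of the implicit midpoint rule.

Now take the Lobatto IIIA or IIIB method with $s\ge3$ stages \cite[II.1]{HLW}. Its abscissae are $0=c_1<\cdots<c_s=1$, and its weights are positive. Its stability function is the diagonal Pad\'e approximant of degree $s-1$. This is not a proper power, since a root would be a rational approximation of an exponential of order more than twice its degree. The tableaux are not symplectic, because $a_{11}=0$ for IIIA and $a_{ss}=0$ for IIIB. By Corollary \ref{cor:simple}, a reciprocal folding would have to merge exactly the stages $1$ and $s$. We take $\tau_s=1$ and all other offsets zero.

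For IIIA the first row of the tableau vanishes. For $1<j<s$ we find:
\[
\frac{\bar\Theta_{1j}(x)}x=\frac{b_j}{e^x-1},\qquad
\frac{\bar\Theta_{j1}(x)}x=a_{j1}+a_{js}e^x+\frac{b_1+b_se^x}{e^x-1}.
\]
Letting $x\to+\infty$ in \eqref{recip} forces $a_{js}=0$. Let $\mathcal P$ be the Legendre polynomial of degree $s-1$ on $[0,1]$, so that $\mathcal P'(c_j)=0$. Legendre's equation gives $\int_0^{c_j}\mathcal P=0$. Hence $a_{js}$ is a nonzero multiple of
\[
\int_0^{c_j}t\,\mathcal P'(t)\,dt=c_j\,\mathcal P(c_j)\ne0 ,
\]
and the folding is not reciprocal.

For IIIB, equation \eqref{fold} in a column $1<k<s$ forces $a_{1k}=0$. However $a_{1k}=b_k\,a^{\mathrm{IIIA}}_{s+1-k,\,s}/b_1\neq0$, so the folding does not exist.

Thus both families show the drift \eqref{driftlaw} for every $s\ge3$. Compare with \cite{FHP} for $s=3$, and with \cite{HZ} for conjugate symplecticity.

\subsection{The average vector field method}

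This method \cite{QM} is $y_1=y_0+h\int_0^1f\big((1-t)y_0+ty_1\big)dt$. In the notation of section \ref{sect:exact}:
\[
R(x)=\frac{2+x}{2-x},\qquad
\gamma_1(x,0,-x)=-\frac{1}{1-x^2/4},\qquad
\gamma_2(x,0,-x)=-\frac{1-x^2/12}{1-x^2/4}.
\]
The two sides of \eqref{logR} are:
\[
\log R(x)=x+\frac{x^3}{12}+\frac{x^5}{80}+\cdots,\qquad
\frac{x}{1-x^2/12}=x+\frac{x^3}{12}+\frac{x^5}{144}+\cdots .
\]
They first differ by $x^5/180$. This agrees with the known fact that the method is conjugate symplectic up to order four and no further \cite{CMOQ,HZ}.

\end{document}
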